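\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\arm}{\mathrm{Arm}}

\title{Decision Trees and the Conductivity of High-Dimensional Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

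\begin{document}

\maketitle

\begin{abstract}
In 1976 de Gennes predicted that above six dimensions the electrical conductivity of bond percolation at $p_c+\eps$ vanishes like $\eps^3$. We prove this, up to constant factors, for $\Z^d$ with $d\ge 11$ and for sufficiently spread-out lattices with $d>6$. We also show that the flow constant and the surface tension have order $\eps^{5/2}$, and that the shortest open crossing of a large cube has length of order $\eps^{-1/2}$ times its side. The proof uses a decision tree generalization of the sprinkling inequality of Aizenman, Chayes, Chayes, Fr\"ohlich and Russo (ACCFR).
\end{abstract}

\section{Introduction}

Put a unit resistor on every open edge of Bernoulli bond percolation on $\Z^d$. The conductance between two opposite faces of a large cube of side $n$ is then about $\sigma(p)n^{d-2}$, where $\sigma(p)$ is called the \emph{conductivity}. The behavior of $\sigma(p)$ as $p\downarrow p_c$ is one of the oldest questions about percolation, see \cite[Chapter~11]{K}, \cite{GK} and \cite[Chapter~13]{Gr}. One expects $\sigma(p_c+\eps)\approx\eps^t$. The nodes-and-links picture of Skal and Shklovskii \cite{SS} and de Gennes \cite{dG} gives the conjectured value $t=3$ for $d>6$.

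The closest rigorous work is by Chayes and Chayes \cite{CC}, who compared the conductivity with the density of the backbone and with the maximal flow. Together with \cite{BA}, their bounds give $\sigma(p_c+\eps)\le C\eps^2$ in high dimensions. Positivity of $\sigma(p)$ for $p>p_c$ follows from the Grimmett--Marstrand theorem \cite{GM}, which has a new proof in \cite{DERST}. Its quantitative form \cite{DKT} works at the scale $\exp(C\eps^{-2})$. In high dimensions much is now known about critical and subcritical clusters \cite{KN09,KN11,HMS,CHS,BH} and about invasion percolation \cite{MSF}. To our knowledge, the conjecture $t=3$ has remained open.

Our method resembles that of Gladkov \cite{G}, which builds on \cite{GZ}. There a decision tree builds a set of edges, and two independent configurations are spliced along this set. The spliced configuration is again a percolation. Gladkov showed, by induction over the nodes of the tree, that the Harris--Kleitman and van den Berg--Kesten (vdBK) inequalities remain true when the set is chosen in this adaptive way. He then obtained new estimates by bounding one probability from both sides for a well-chosen tree. We prove a decision tree version of a third classical tool, the ACCFR inequality \cite{ACCFR}. Our tree explores critical clusters in spliced configurations and puts each of them, as a whole, inside or outside the set it builds.

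The paper is organized as follows. Section~\ref{sec:notation} contains the definitions and the known estimates that we use. Section~\ref{sec:ACCFR} proves the decision tree ACCFR inequality. Section~\ref{sec:cluster} studies one critical cluster among obstacles, and Section~\ref{sec:tree} constructs the tree. Sections~\ref{sec:cond}--\ref{sec:random} derive the theorems below.

Let $G$ be the graph on $\Z^d$ where $x$ and $y$ are adjacent if $0<\|x-y\|_1\le L$. So $L=1$ is the nearest-neighbor lattice. We write $\|x\|$ for the sup norm, $\br{x}=\max(1,\|x\|)$ and $\tau(x,y)=\P_{p_c}(x\lra y)$. All our theorems assume that
\begin{equation}\label{eq:T}
d>6\qquad\text{and}\qquad c\br{x-y}^{2-d}\le\tau(x,y)\le C\br{x-y}^{2-d}\quad\text{for all }x,y.
\end{equation}
This is known for $L=1$ and $d\ge11$ \cite{H08,FH}, and for every $d>6$ when $L$ is large \cite{HHS}.

Let $\Lambda_n=\{0,\dots,n\}^d$, with faces $F^-=\{x\in\Lambda_n:x_1<L\}$ and $F^+=\{x\in\Lambda_n:x_1>n-L\}$. For $q\ge1$ put
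\[
\cC_q(n)=\min\Big\{\sum_{xy\text{ open in }\Lambda_n}|f(x)-f(y)|^q\ :\ f=0\text{ on }F^-,\ f=1\text{ on }F^+\Big\}.
\]
By the Dirichlet principle, $\cC_2(n)$ is the effective conductance between the faces.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:T}. There are $c,C,\eps_0>0$ such that for $p=p_c+\eps$ with $0<\eps<\eps_0$, almost surely for all large $n$,
\[
c\,\eps^3\le n^{2-d}\,\cC_2(n)\le C\eps^3 .
\]
\end{theorem}

This is a case of a more general result. A \emph{crossing} is a self-avoiding open path in $\Lambda_n$ from $F^-$ to $F^+$. Let $\Phi_n$ be the maximal number of edge-disjoint crossings, and let $\Gamma_n$ be the length of the shortest crossing.

\begin{theorem}\label{thm:all}
Assume \eqref{eq:T}. There are $c,C,\eps_0>0$ such that for $p=p_c+\eps$ with $0<\eps<\eps_0$, almost surely for all large $n$,
\begin{gather}
c\,\eps^{5/2}\le n^{1-d}\,\Phi_n\le C\eps^{5/2},\label{eq:flow}\\
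c\,\eps^{-1/2}\le n^{-1}\,\Gamma_n\le C\eps^{-1/2},\label{eq:length}\\
c^q\eps^{2+q/2}\le n^{q-d}\,\cC_q(n)\le C^q\eps^{2+q/2}\quad\text{for all }q\ge1.\label{eq:q}
\end{gather}
\end{theorem}

The exponent in \eqref{eq:q} agrees with the prediction of Straley and Kenkel \cite{SK} for nonlinear resistors. Next, we find the order of the surface tension.

\begin{theorem}\label{thm:tension}
Assume \eqref{eq:T}. There are $c,C,\eps_0>0$ such that for $p=p_c+\eps$ with $0<\eps<\eps_0$ and all $n\ge n_0(\eps)$,
\[
\exp\big(-C\eps^{5/2}n^{d-1}\big)\le\P_p(\Lambda_n\text{ has no crossing})\le\exp\big(-c\,\eps^{5/2}n^{d-1}\big).
\]
\end{theorem}

Finally, Kogut and Straley \cite{KS,St} predicted that $t$ stops being universal when the resistances have a heavy tail. Theorem~\ref{thm:random} confirms this: for a tail of index $a$, the exponent is $\max(3,2+1/a)$.

\section{Definitions and notation}\label{sec:notation}

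We identify a configuration $\omega$ with its set of open edges. Throughout, $p=p_c+\eps$ and $\eps>0$ is small. Unless we say otherwise, $c$ and $C$ are positive constants that depend only on $G$ and can change from line to line. We write $B(x,r)=\{y\in\Z^d:\|y-x\|\le r\}$.

\begin{definition}
Consider a family of independent bits. It may contain the edges of several percolation configurations and some auxiliary bits. A \emph{decision tree} is a finite rooted tree in which every internal node queries a bit, and the answer selects the next node. The list of queries and answers so far is called the \emph{past}.
\end{definition}

As in \cite{G}, for a set of edges $I$ we denote by $\omega\to_I\omega'$ the configuration equal to $\omega$ on $I$ and to $\omega'$ elsewhere. We need the following form of \cite[Lemma~4.2]{GZ}, which is also \cite[Lemma~3.1]{G}.

\begin{lemma}\label{lm:splice}
Let $\omega$ and $\tilde\omega$ be independent percolations with the same law. Suppose that on the way to some node a decision tree has queried $\omega$ on the set $I$ and has not queried $\tilde\omega$. Conditionally on reaching this node, $\tilde\omega\to_I\omega$ has the law of $\omega$.
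\end{lemma}
\begin{proof}
Reaching the node prescribes the values of the bits queried on the way to it. The configuration $\tilde\omega\to_I\omega$ consists of other bits.
\end{proof}

Let $\arm_r$ be the event that $0$ is connected to a vertex $x$ with $\|x\|\ge r$. Under \eqref{eq:T}, the following estimates hold for $r\ge1$ and $0<\eps<p_c$:
\begin{gather}
\P_{p_c}(\arm_r)\le Cr^{-2},\label{eq:arm}\\
\P_{p_c}(\text{the cluster of $0$ has a vertex at graph distance $r$ from $0$ in }\omega)\le Cr^{-1},\label{eq:intarm}\\
\P_{p_c-\eps}(0\lra x)\le C\exp\big(-c\sqrt\eps\,\|x\|\big).\label{eq:sub}
\end{gather}
The first two are due to Kozma and Nachmias \cite{KN11,KN09}. The third is contained in \cite[Theorem~1.1]{HMS}, see also \cite{H90,CHS}.

We use the tree-graph bound \cite{AN}, a consequence of the vdBK inequality: for $D\subseteq\Z^d$,
\begin{equation}\label{eq:tree}
\P_{p_c}(b\lra x\text{ and }b\lra y\text{ inside }D)\le\sum_{z\in D}\tau(b,z)\tau(z,x)\tau(z,y).
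\end{equation}
We also use the elementary sums
\begin{equation}\label{eq:sums}
\sum_{y\in Y}\br{x-y}^{2-d}\le C|Y|^{2/d},\qquad
\sum_{z\in\Z^d}\br{x-z}^{2-d}\br{z-y}^{2-d}\le C\br{x-y}^{4-d}.
\end{equation}

Lastly, we recall the Chernoff bounds for an adapted sequence $Z_1,\dots,Z_T$ with values in $[0,z]$. Write $Z$ for its sum. Then
\begin{equation}\label{eq:chernoff}
\begin{aligned}
\P(Z\ge2\mu)&\le e^{-\mu/(8z)}&&\text{if }\E(Z_t\mid\mathcal F_{t-1})\le\mu/T\text{ for all }t,\\
\P(Z\le\mu/2)&\le e^{-\mu/(8z)}&&\text{if }\E(Z_t\mid\mathcal F_{t-1})\ge\mu/T\text{ for all }t.
\end{aligned}
\end{equation}
Both follow by iterating $\E(e^{hZ_t/z}\mid\mathcal F_{t-1})\le\exp\big((e^h-1)\E(Z_t\mid\mathcal F_{t-1})/z\big)$ with $h=\pm\log2$.

\section{Decision tree ACCFR inequality}\label{sec:ACCFR}

Let $\cA$ be an increasing event that depends on finitely many edges and fails for the empty configuration. The \emph{depth} $h_\cA(\omega)$ is the least number of edges one has to close in $\omega$ to leave $\cA$. The ACCFR inequality says that if $\cA$ is very likely to survive an independent thinning of $\omega$, then the depth is large. We let a decision tree choose which edges are thinned together.

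\begin{definition}
Let $0<\eta<1$. An \emph{$\eta$-thinning tree} is a decision tree with additional \emph{coin nodes}. A coin node is labeled by a set of edges, called its \emph{piece}, and has two children, ``discard'' and ``keep''. The tree moves to the first with probability $\eta$ and to the second otherwise, independently of all bits and all other coins. The pieces on every path from the root must be pairwise disjoint. The set $S$ \emph{built} by the tree is the union of the kept pieces.
\end{definition}

Note that a piece may depend on the configuration and on the earlier coins.

\begin{theorem}[Decision tree ACCFR inequality]\label{thm:ACCFR}
Let $\omega$ be a configuration determined by the bits, and let $S$ be built by an $\eta$-thinning tree. Then
\[
\E\,\eta^{h_\cA(\omega)}\le\P(\omega\cap S\notin\cA).
\]
\end{theorem}
\begin{proof}
Fix the values of all bits, so that $\omega$ is fixed and only the coins are random. Choose a set $Z$ of $h_\cA(\omega)$ edges with $\omega\setminus Z\notin\cA$. For a node $N$, let $k(N)$ be the number of edges of $Z$ that lie in no piece strictly above $N$. We claim that, started from $N$, the tree keeps no piece meeting $Z$ with probability at least $\eta^{k(N)}$.

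We use induction from the leaves, where the claim is trivial. If $N$ queries a bit, or if its piece misses $Z$, then its children have the same value of $k$ and the claim passes to $N$. If the piece of $N$ meets $Z$, then by disjointness of the pieces its children have $k\le k(N)-1$. So the probability in question is at least $\eta\cdot\eta^{k(N)-1}$.

At the root we get that $S\cap Z=\varnothing$ with probability at least $\eta^{|Z|}$. In this case $\omega\cap S\subseteq\omega\setminus Z$, so $\omega\cap S\notin\cA$. It remains to average over the bits.
\end{proof}

\begin{example}
If every edge is a piece by itself, then $\omega\cap S$ is a percolation with parameter $(1-\eta)p$. We get $\P_p(h_\cA\le m)\le\eta^{-m}\,\P_{(1-\eta)p}(\cA^c)$, which is the usual ACCFR inequality \cite{ACCFR}, \cite[Theorem~2.45]{Gr}.
\end{example}

For the event that $\Lambda_n$ has a crossing, the depth equals $\Phi_n$ by Menger's theorem. In the example one needs $\eta=O(\eps)$ to stay supercritical, which loses a factor $\log(1/\eps)$ in $\Phi_n$. Our pieces will have up to order $\eps^{-2}$ edges, and $\eta$ will not depend on $\eps$.

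\section{A critical cluster among obstacles}\label{sec:cluster}

For integers $R,\ell\ge1$ and $M\ge4$, put
\[
Q=\{0,\dots,R-1\}^d,\qquad D=B(0,MR),\qquad D^+=B(0,3MR),
\]
\[
g(x)=(\ell+\|x\|)^{2-d}\,\mathbf 1_{\|x\|\le2MR}.
\]
The next lemma says that a cluster started at a point of low potential hardly notices the obstacles, and adds little to their $g$-energy.

\begin{lemma}\label{lm:cluster}
There are integers $M\ge4$, $C_1\ge1$ and constants $0<\delta<1$, $0<c_0\le1\le C_0$, depending only on $G$, with the following property. Let $0<\lambda\le1$ and put
\[
s=C_1R^4,\qquad\beta=\ell^{6-d}+\lambda^{2/(d-2)}.
\]
Assume $\beta\le c_0/C_0$. Let $X\subset\Z^d$ and $b\in B(0,3R)$ satisfy
\begin{equation}\label{eq:hyp}
|X\cap D^+|\le\lambda R^{d-2},\qquad\sum_{y\in X\cap D}\br{b-y}^{2-d}\le\delta.
\end{equation}
In particular, $b\notin X$. Let $K$ be the cluster of $b$ in critical percolation restricted to $D\setminus X$, and let $W=\sum_{x\in K}\sum_{y\in X\cup K}g(x-y)$. Then
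\[
\E|K|\le C_0R^2,\qquad\E W\le C_0\beta R^2,\qquad\E\big[\,|K\cap Q|;\ |K|<s,\ W<s\,\big]\ge c_0R^2 .
\]
\end{lemma}
\begin{proof}
We first choose $c_0$ and $M$. Let $N$ be the number of vertices of $Q$ connected to $b$ in the whole lattice. By \eqref{eq:T} we have $\E N\ge5c_0R^2$ for some $0<c_0\le1$. By \eqref{eq:tree} and \eqref{eq:sums},
\[
\E N^2\le\sum_z\tau(b,z)\Big(\sum_{x\in Q}\tau(z,x)\Big)^2\le CR^2\sum_{x\in Q}\br{b-x}^{4-d}\le CR^6 .
\]
The Cauchy--Schwarz inequality and \eqref{eq:arm} give
\[
\E[N;\text{ the cluster of $b$ leaves }D]\le\frac{CR^2}{M-3}.
\]
Fix $M$ so that this is at most $c_0R^2$. Then $\sum_{x\in Q}\P(b\lra x\text{ inside }D)\ge4c_0R^2$.

If $b\lra x$ inside $D$ but $x\notin K$, then an open self-avoiding path from $b$ to $x$ visits $X\cap D$. By the vdBK inequality, the expected number of such $x\in Q$ is at most
\[
\sum_{y\in X\cap D}\tau(b,y)\sum_{x\in Q}\tau(y,x)\le C\delta R^2 .
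\]
Fix $\delta$ so that this is at most $c_0R^2$. Then $\E|K\cap Q|\ge3c_0R^2$.

Since $K\subseteq D$, we have $\E|K|\le CR^2$, and \eqref{eq:tree} gives $\E|K|^2\le CR^6$. Fix $C_1$ so that $\E|K|^2/s\le c_0R^2$.

Now we bound $\E W$. By \eqref{eq:tree} and \eqref{eq:sums}, the terms with $y\in K$ contribute at most
\[
\sum_{z\in D}\tau(b,z)\sum_{x,y}\tau(z,x)\tau(z,y)g(x-y)\le CR^2\sum_w\br w^{4-d}(\ell+\|w\|)^{2-d}\le C\ell^{6-d}R^2,
\]
where we used $d>6$. The terms with $y\in X$ vanish unless $y\in D^+$, so they contribute at most $C\sum_{y\in X\cap D^+}\br{b-y}^{4-d}$. By H\"older's inequality and \eqref{eq:hyp},
\[
\sum_{y\in X\cap D}\br{b-y}^{4-d}\le\delta^{\frac{d-4}{d-2}}\,|X\cap D|^{\frac2{d-2}}\le\lambda^{\frac2{d-2}}R^2 .
\]
The points of $D^+\setminus D$ are at distance at least $R$ from $b$, so they add at most $\lambda R^2$ to the sum. Hence the first two claims hold for a large enough $C_0$.

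Finally, by Markov's inequality,
\[
\E\big[\,|K\cap Q|;\ |K|<s,\ W<s\,\big]\ge\E|K\cap Q|-\frac{\E|K|^2}{s}-s\,\P(W\ge s)\ge2c_0R^2-\E W\ge c_0R^2 .\qedhere
\]
\end{proof}

\section{A thinning tree that crosses the cube}\label{sec:tree}

This section proves the main technical result.

\begin{mainlemma}\label{lm:main}
Assume \eqref{eq:T}. There are $\eta\in(0,1)$ and $c,\eps_0>0$ such that for $0<\eps<\eps_0$ and $n\ge n_0(\eps)$,
\[
\E_p\,\eta^{\Phi_n}\le\exp\big(-c\,\eps^{5/2}n^{d-1}\big).
\]
\end{mainlemma}

The tree moves through blocks of side $R\asymp\eps^{-1/2}$. In each block it joins critical clusters to the explored set by sprinkled edges, until it has found order $R^{d-2}$ new vertices. One cluster supplies at most order $R^4$ of them, so a block fails with probability $\exp(-cR^{d-6})$.

Several ingredients are borrowed. The block-by-block scheme is the dynamic renormalization of \cite{GM}. The count $R^{d-6}$ of large clusters in a box goes back to Aizenman \cite{A}. Sprinkling between large mean-field clusters is used on finite graphs in \cite{HN}. Moving a starting point by a bounded distance to make a triangle diagram small is an idea of \cite{AN}.

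\subsection{Parameters and bookkeeping}

Take the constants from Lemma~\ref{lm:cluster} and put $J=(8M+1)^d$ and $\alpha=c_0/(64C_0)$. The other parameters are chosen in this order:
\begin{enumerate}
\item $\ell$ large and $\lambda$ small, so that $\beta$ is small, and in particular $\beta\le c_0/C_0$;
\item $\eta\le1/2$ small depending on $\ell$;
\item $\eps$ small depending on $\ell$, $\lambda$ and $\eta$.
\end{enumerate}
The first two choices depend only on $G$. In this section the constants $C$ do not depend on $\ell,\lambda,\eta$, while the constants $c$ may.

Write $\omega=\omega_0\cup\omega_1$, where $\omega_0$ and $\omega_1$ are independent percolations with parameters $p_c$ and $\eps'=\eps/(1-p_c)$. Then $\omega$ has law $\P_p$. An edge is called \emph{tested} once the tree has queried it in $\omega_1$. Put
\[
\pi=p_c^{d\ell},\qquad\rho=\eps'\pi,\qquad R=\big\lfloor(10C_0\eta\rho)^{-1/2}\big\rfloor,\qquad V=\frac{\lambda R^{d-2}}{J},\qquad T=\lfloor\eta V\rfloor .
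\]
Then $R\asymp\eps^{-1/2}$. Since $s=C_1R^4$ and $d>6$, for small $\eps$ we have $R\ge\ell$ and
\begin{equation}\label{eq:param}
\frac V{16C_0}\le T\rho R^2\le\frac V{8C_0},\qquad 4s\le\min(\eta,\beta)V .
\end{equation}

A \emph{block} is a point $u\in\Z^d$ with $-1\le u_1\le\lfloor n/R\rfloor+1$ and $M\le u_i\le n/R-M$ for $i\ge2$. The blocks with the smallest and the largest $u_1$ form the \emph{first} and the \emph{last layer}. Two blocks are \emph{adjacent} if their $\ell^1$-distance is $1$. Let $Q_u$, $D_u$, $D_u^+$ be the translates of $Q$, $D$, $D^+$ by $Ru$. All $D_u$ lie in the strip $\Z\times\{0,\dots,n\}^{d-1}$, and each $D_u^+$ meets at most $J$ of the sets $D_v$.

The tree maintains a set $X$ of \emph{used} vertices, which are added one at a time. Every used vertex is declared \emph{live} or \emph{dead}, and keeps this status. The \emph{charge} of $x\in X$ is the sum of $g(x-y)$ over all $y\in X$ added no later than $x$. Every used vertex and every tested edge is assigned to a block. The work of the tree is divided into trials, and between trials the following will hold.

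\begin{itemize}
\item[(a)] Every edge queried in $\omega_0$ has an endpoint in $X$.
\item[(b)] Every live vertex is joined to the half-space $\{x_1<0\}$ by an $\omega$-open path in the strip whose edges lie in kept pieces.
\item[(c)] The vertices and tested edges assigned to a block $u$ lie in $D_u$. There are at most $V$ such vertices, their total charge is at most $\beta V$, and at most $\eta V$ of them are dead. There are at most $\eta V$ such edges.
\end{itemize}

Some blocks will be declared \emph{good}. A good block $w$ comes with a set $Y_w\subseteq Q_w$ of at least $\alpha V$ live vertices.

At the start, the blocks of the first layer are good. For such $w$ we put $Y_w=Q_w\cap k\Z^d$, where $k=\lfloor R(2/V)^{1/d}\rfloor$. We add these vertices to $X$ in any order, declare them live and assign them to $w$. As $\eps\to0$, both $k$ and $R/k$ tend to infinity, so $|Y_w|/V\to1/2$. The charge of each of these vertices is at most
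\[
\sum_{z\in k\Z^d}g(z)\le\ell^{2-d}+CR^2k^{-d}\le\ell^{2-d}+C\lambda\le\beta
\]
for small $\lambda$. So (a)--(c) hold at the start.

\begin{lemma}\label{lm:launch}
Assume (c). Let $w$ be a good block and let $u$ be adjacent to it. Then there is a self-avoiding path $v_0,v_1,\dots,v_j=b$ in $B(Ru,3R)$ with $1\le j\le d\ell$, such that $v_0$ is live, $v_1,\dots,v_j\notin X$, the edge $v_0v_1$ is not tested, and
\begin{equation}\label{eq:potential}
\sum_{y\in X\cap D_u}\br{b-y}^{2-d}\le\delta .
\end{equation}
\end{lemma}
\begin{proof}
For $a\in Y_w$ we have $B(a,\ell)\subseteq B(Ru,3R)\subseteq D_u$. Call $a$ \emph{spoiled} if $B(a,\ell)$ contains a dead vertex or an endpoint of a tested edge. By (c), there are at most $3J\eta V(2\ell+1)^d$ spoiled vertices.

Call $a$ \emph{crowded} if \eqref{eq:potential} fails for all $b\in B(a,\ell)$. For $y\in D_u$, the average of $\br{b-y}^{2-d}$ over $b\in B(a,\ell)$ is at most $Cg(a-y)$. So the number of crowded vertices is at most
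\[
\frac C\delta\sum_{a,y\in X\cap D_u}g(a-y)\le\frac C\delta\cdot2J\beta V .
\]
Here we used that each unordered pair is counted in the charge of its later vertex.

By the choice of $\beta$ and then of $\eta$, both counts are at most $\alpha V/3$. So some $a\in Y_w$ is neither spoiled nor crowded. Take $b\in B(a,\ell)$ satisfying \eqref{eq:potential}. Then $b\notin X$, because $\delta<1$. Join $a$ to $b$ by a shortest nearest-neighbor path. It stays in $B(a,\ell)$ and has at most $d\ell$ edges. Let $v_0$ be its last vertex in $X$, and keep the part of the path from $v_0$ to $b$.
\end{proof}

\subsection{The tree}

As long as some block $u$ outside the first layer is unexamined and adjacent to a good block $w$, the tree picks such a pair and \emph{examines} $u$. All choices are made by a fixed rule. The examination consists of at most $T$ trials, and everything used or tested in them is assigned to $u$. A \emph{trial} goes as follows.

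\begin{enumerate}
\item Take a path $v_0,\dots,v_j=b$ from Lemma~\ref{lm:launch} and test $v_0v_1$. If it is closed in $\omega_1$, the trial ends.

\item Query the other $j-1$ edges of the path in $\omega_0$, and query a new auxiliary bit equal to $1$ with probability $p_c^{d\ell-j+1}$. If these edges are open and the bit equals $1$, the trial is \emph{launched}. Otherwise go to step~5.

\item Let $I$ be the set of all edges queried in $\omega_0$ so far, and let $\tilde\omega$ be a new independent critical percolation. Let $K$ be the cluster of $b$ in $\tilde\omega\to_I\omega_0$ restricted to $D_u\setminus X$, where $X$ is taken at the start of the trial. Explore $K$ from $b$, reading one edge at a time from a found vertex to a vertex not yet found. Add each vertex to $X$ as soon as it is found. Stop when $K$ is exhausted, or when the number or the total charge of the found vertices is at least $s$. Call the set of found vertices $K'$.

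\item Form a piece from the edges of the path and the edges by which the vertices of $K'$ were found. Toss its coin. Declare the vertices of $K'$ live if the piece is kept, and dead if it is discarded.

\item Add to $X$ those of $v_1,\dots,v_j$ that are not yet in it, and declare them dead.
\end{enumerate}

After each trial we look at the vertices assigned to $u$. We \emph{abort} the examination if their number exceeds $V/2$, or their total charge exceeds $\beta V/2$, or more than $\eta V/2$ of them are dead. At the end, let $Y_u$ be the set of live vertices of $Q_u$ assigned to $u$. The block is good if the examination was not aborted and $|Y_u|\ge\alpha V$. Otherwise it is \emph{bad}.

\begin{lemma}\label{lm:valid}
This procedure is an $\eta$-thinning tree, and it preserves (a)--(c).
\end{lemma}
\begin{proof}
Every edge of a piece has an endpoint outside $X$ before its trial, and both endpoints in $X$ after it. So the pieces are disjoint. Every edge queried in $\omega_0$ during a trial has an endpoint in $K'\cup\{v_1,\dots,v_j\}$, which gives (a).

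By (a), the only edges of $I$ with both endpoints in $D_u\setminus X$ are those queried in step~2. In a launched trial they are open in $\omega_0$. So every edge in $D_u\setminus X$ that is open in $\tilde\omega\to_I\omega_0$ is also open in $\omega_0$. Hence the piece is $\omega$-open, and it joins $K'$ to the live vertex $v_0$. This gives (b).

A trial adds at most $s+d\ell\le2s$ vertices. By the abort rule and \eqref{eq:param}, the bounds in (c) on the numbers of vertices and of dead vertices are preserved. In particular, at all times
\begin{equation}\label{eq:local}
|X\cap D_u^+|\le JV=\lambda R^{d-2}.
\end{equation}
By \eqref{eq:sums} and \eqref{eq:local}, the charge of any one vertex is at most $CR^{2-4/d}$. So a trial adds charge at most $s+(d\ell+1)CR^{2-4/d}\le2s$, and the bound on the charge is preserved as well. At most $T\le\eta V$ edges are tested in one examination.
\end{proof}

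\begin{lemma}\label{lm:block}
Given the past at the start of its examination, a block is bad with probability at most $\zeta:=4\exp(-cR^{d-6})$.
\end{lemma}
\begin{proof}
Condition on the past at the start of a trial. The edge $v_0v_1$ is not tested, and by (a) the other edges of the path have not been queried in $\omega_0$. So the trial passes step~1 with probability $\eps'=\rho/\pi$, and it is launched with probability exactly $\rho$.

Given a launch, $\tilde\omega\to_I\omega_0$ is a critical percolation by Lemma~\ref{lm:splice}. By \eqref{eq:potential} and \eqref{eq:local}, Lemma~\ref{lm:cluster} applies to $K$, after a translation by $Ru$. The total charge of $K'$ is at most $W$, and $K'=K$ if $|K|<s$ and $W<s$. The coin is independent of $K'$. So for small $\eps$ the expected contributions of the trial are as follows:
\[
\begin{array}{ll}
\text{vertices:}&\text{at most }\rho\,(C_0R^2+d\ell/\pi)\le2C_0\rho R^2,\\[3pt]
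\text{charge:}&\text{at most }\rho\,(C_0\beta R^2+Cd\ell R^{2-4/d}/\pi)\le2C_0\beta\rho R^2,\\[3pt]
\text{dead vertices:}&\text{at most }\rho\,(C_0\eta R^2+d\ell/\pi)\le2C_0\eta\rho R^2,\\[3pt]
\text{live vertices in }Q_u\text{:}&\text{at least }(1-\eta)c_0\rho R^2\ge c_0\rho R^2/2.
\end{array}
\]
By \eqref{eq:param}, the first three bounds are at most $V/(4T)$, $\beta V/(4T)$ and $\eta V/(4T)$, and the fourth is at least $2\alpha V/T$. All four contributions lie in $[0,2s]$. For the trials omitted after an abort, define the first three contributions to be $0$ and the fourth to be $2s$. The bounds on the conditional expectations remain true.

If the block is bad, then one of the first three sums exceeds $V/2$, $\beta V/2$ or $\eta V/2$ respectively, or the fourth is less than $\alpha V$. By \eqref{eq:chernoff}, each of these events has probability at most $\exp(-cV/s)$. Finally, $V/s$ is a constant multiple of $R^{d-6}$.
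\end{proof}

\subsection{Proof of Main Lemma~\ref{lm:main}}

Let $\cA$ be the event that $\Lambda_n$ has a crossing, and let $S$ be the set built by our tree. We bound $\P(\omega\cap S\notin\cA)$ from both sides. By Theorem~\ref{thm:ACCFR} and Menger's theorem,
\begin{equation}\label{eq:below}
\P(\omega\cap S\notin\cA)\ge\E_p\,\eta^{\Phi_n}.
\end{equation}

Suppose that a block of the last layer is good. By (b), $\omega\cap S$ contains a path in the strip from $\{x_1<0\}$ to $\{x_1>n\}$. Stop it on its first visit to $\{x_1>n\}$. The part strictly between this visit and the last preceding visit to $\{x_1<0\}$ joins $F^-$ to $F^+$ in $\Lambda_n$. So $\omega\cap S\notin\cA$ implies that the last layer has no good block.

Let $N$ be the number of values taken by each of $u_2,\dots,u_d$. For large $n$ we have $N\ge n/(2R)$, and $u_1$ takes at most $2^N$ values. Fixing $u_3,\dots,u_d$ splits the blocks into $N^{d-2}$ planar rectangles. When the tree stops, every block adjacent to a good one is good or bad. So a path of adjacent blocks that starts in the first layer and avoids bad blocks consists of good blocks.

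If the last layer has no good block, then by planar duality each rectangle is crossed in the $u_2$-direction by a self-avoiding path of bad blocks, with diagonal steps allowed. There are at most $2^N8^N$ choices for the first $N$ blocks of such a path. By Lemma~\ref{lm:block} and successive conditioning, any $m$ given blocks are all bad with probability at most $\zeta^m$. Therefore, for small $\eps$,
\begin{equation}\label{eq:above}
\P(\omega\cap S\notin\cA)\le(16\zeta)^{N^{d-1}}\le\exp\big(-cR^{d-6}(n/R)^{d-1}\big)=\exp\big(-cR^{-5}n^{d-1}\big).
\end{equation}
Since $R\asymp\eps^{-1/2}$, the lemma follows from \eqref{eq:below} and \eqref{eq:above}.
\qed

\section{The conductivity exponent equals 3}\label{sec:cond}

\subsection{Backbone and shortest crossing}

The \emph{backbone} $H_n$ is the set of edges that lie on some crossing of $\Lambda_n$. Put $\xi=\lceil\eps^{-1/2}\rceil$. We use the standard thinning: for $p'<p$, keeping each open edge with probability $p'/p$ turns $\P_p$ into $\P_{p'}$, and preserves a given open path of length $k$ with probability $(p'/p)^k$.

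\begin{lemma}\label{lm:backbone}
We have $\P_p(\arm_\xi)\le C\eps$. Moreover, almost surely for all large $n$,
\[
|H_n|\le C\eps^2n^d\qquad\text{and}\qquad\Gamma_n\ge c\,\eps^{-1/2}n .
\]
\end{lemma}
\begin{proof}
On $\arm_\xi$ there is an open path from $0$ that either realizes $\arm_\xi$ with at most $\xi^2$ edges, or is a geodesic of $\omega$ of length $\xi^2$. A geodesic that survives the thinning remains a geodesic. Thinning to $p_c$ and using \eqref{eq:arm} and \eqref{eq:intarm}, we get
\[
\P_p(\arm_\xi)\le(p/p_c)^{\xi^2}\,C\xi^{-2}\le C\eps .
\]

Call a vertex \emph{double} if two edge-disjoint open paths lead from it to distance at least $\xi$. By the vdBK inequality this has probability at most $C\eps^2$. A vertex on a crossing is double unless it is within distance $\xi$ of $F^-\cup F^+$. So the bound on $|H_n|$ follows from the ergodic theorem.

Thinning to $p_c-\eps$ and using \eqref{eq:sub}, we get for large $n$
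\begin{equation}\label{eq:short}
\P_p(\Gamma_n\le k)\le e^{C\eps k}\,\P_{p_c-\eps}(\Lambda_n\text{ has a crossing})\le e^{C\eps k}\,Cn^{2d}e^{-c\sqrt\eps\,n}.
\end{equation}
For $k=c'\eps^{-1/2}n$ with small $c'$ this is summable in $n$, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:all}}

By Main Lemma~\ref{lm:main} and Markov's inequality,
\[
\P_p(\Phi_n\le m)\le\eta^{-m}\exp\big(-c\,\eps^{5/2}n^{d-1}\big).
\]
Since $\eta$ does not depend on $\eps$, this is summable in $n$ for $m=c'\eps^{5/2}n^{d-1}$ with a small constant $c'$. This proves the lower bound in \eqref{eq:flow}. The lower bound in \eqref{eq:length} is in Lemma~\ref{lm:backbone}. All crossings lie in the backbone, so $\Phi_n\Gamma_n\le|H_n|\le C\eps^2n^d$. This turns the two lower bounds into the two upper bounds.

To get \eqref{eq:q} we use the length--area comparison
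\begin{equation}\label{eq:lengtharea}
\frac{\Phi_n^q}{|H_n|^{q-1}}\le\cC_q(n)\le\frac{|H_n|}{\Gamma_n^q}.
\end{equation}
Bounds of this kind are classical, see \cite{K,CC} for their use in percolation. Write $|df(e)|$ for the absolute increment of $f$ along $e$. An admissible $f$ changes by $1$ along every crossing. So by H\"older's inequality,
\[
\Phi_n\le\sum_{e\in H_n}|df(e)|\le|H_n|^{1-1/q}\Big(\sum_{e\in H_n}|df(e)|^q\Big)^{1/q},
\]
which is the first inequality in \eqref{eq:lengtharea}.

For the second, give length $1$ to the edges of $H_n$ and length $0$ to the other open edges of $\Lambda_n$. Let $\operatorname{dist}(x)\in[0,\infty]$ be the resulting distance from $F^-$, and let $f=\min(1,\operatorname{dist}/\Gamma_n)$. Every open path in $\Lambda_n$ between the faces contains a crossing, so $f$ is admissible. On open edges $|df(e)|\le\mathbf 1_{e\in H_n}/\Gamma_n$, and \eqref{eq:lengtharea} follows.

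Substituting the bounds on $\Phi_n$, $\Gamma_n$ and $|H_n|$ into \eqref{eq:lengtharea} gives \eqref{eq:q}. The case $q=2$ is Theorem~\ref{thm:main}.
\qed

\begin{remark}
On the nearest-neighbor lattice, homogenization theory shows that $n^{2-d}\cC_2(n)$ converges. Up to normalization, the limit is the density $\theta(p)$ of the infinite cluster times the diffusion constant of the walk on it that crosses each open edge at rate one, see \cite{F}. Since $\theta(p)\asymp\eps$ by \cite{BA}, this diffusion constant has order $\eps^2$ for $d\ge11$.
\end{remark}

\section{Proof of Theorem~\ref{thm:tension}}\label{sec:tension}

Let $\mathcal B=\{\Phi_n=0\}$ be the event that there is no crossing. The upper bound follows from Main Lemma~\ref{lm:main}, because $\P_p(\mathcal B)\le\E_p\,\eta^{\Phi_n}$.

For the lower bound we compute relative entropy along a decision tree, as in the work of Dewan and Muirhead \cite{DM}. Let $\P'$ be the product measure where the edges with both endpoints in $\{x_1\ge2\xi\}$ have parameter $p_c-\eps$, and the other edges have parameter $p$. By \eqref{eq:sub}, $\P'(\mathcal B)\to1$ as $n\to\infty$.

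Consider the tree that explores the open clusters of $F^-$ in $\Lambda_n$. It decides $\mathcal B$, and it queries an edge only if one of its endpoints is connected to $F^-$. We may assume $\xi\ge L$. Let $x\in\Lambda_n$. If $x_1\ge2\xi$, then by Lemma~\ref{lm:backbone}
\[
\P'(x\lra F^-)\le\P_p(\arm_\xi)\le C\xi^{-2}.
\]
If $x_1\ge4\xi$, then a path from $x$ stopped on reaching distance $x_1/4$ uses only subcritical edges. So in this case $\P'(x\lra F^-)\le Cx_1^{-2}$ by \eqref{eq:arm}. Summing over $x$, the $\P'$-expected number of queried edges with the changed parameter is at most $Cn^{d-1}/\xi$.

Let $h$ be the relative entropy of the law of the final leaf under $\P'$ with respect to its law under $\P_p$. The relative entropy of $\mathrm{Bernoulli}(p_c-\eps)$ with respect to $\mathrm{Bernoulli}(p)$ is at most $C\eps^2$. By the chain rule,
\[
h\le C\eps^2n^{d-1}/\xi\le C\eps^{5/2}n^{d-1}.
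\]
Since the leaf determines $\mathcal B$, the data processing inequality gives $h\ge\P'(\mathcal B)\log\big(1/\P_p(\mathcal B)\big)-\log2$. Together these two bounds prove the theorem.
\qed

\section{Random resistances}\label{sec:random}

Now let the edges carry i.i.d.\ resistances $r_e\ge1$, independent of $\omega$. Assume that for some $a>0$ we have $\P(r_e\ge z)\asymp z^{-a}$ for $z\ge1$. The conductance $\cC(n)$ between the faces is the minimum of $\sum_{e\text{ open}}|df(e)|^2/r_e$ over the same functions $f$ as before. In this section the constants may depend on the law of $r_e$. Put
\[
m(\eps)=\E\min(r_e,\eps^{-1/a})\asymp
\begin{cases}
1,&a>1,\\
\log(1/\eps),&a=1,\\
\eps^{1-1/a},&a<1.
\end{cases}
\]

\begin{theorem}\label{thm:random}
Assume \eqref{eq:T}. For $p=p_c+\eps$ with $\eps$ small, almost surely for all large $n$,
\[
\frac{c\,\eps^3}{m(\eps)}\le n^{2-d}\,\cC(n)\le\frac{C\eps^3}{m(\eps)} .
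\]
\end{theorem}
\begin{proof}
Note that multiplying the cutoff $\eps^{-1/a}$ by a constant changes $m(\eps)$ by at most a constant factor.

For the lower bound, let $\omega'$ consist of the open edges with $r_e\le A\eps^{-1/a}$. For a large constant $A$, it is a percolation with parameter between $p_c+\eps/2$ and $p_c+\eps$. Define $\Phi_n'$ and $H_n'$ using $\omega'$. Given $\omega'$, the resistance of each of its edges has mean at most $Cm(\eps)$. Apply the ergodic theorem to the resistances of the edges of $\omega'$ at double vertices of $\omega'$, as in Lemma~\ref{lm:backbone}. It gives $\sum_{e\in H_n'}r_e\le C\eps^2m(\eps)n^d$ for large $n$. For the minimizing $f$, the Cauchy--Schwarz inequality gives
\[
(\Phi_n')^2\le\Big(\sum_{e\in H_n'}|df(e)|\Big)^2\le\cC(n)\sum_{e\in H_n'}r_e .
\]
The lower bound now follows from \eqref{eq:flow} for $\omega'$.

For the upper bound, let $z=\kappa\eps^{-1/a}$, $w_e=\min(r_e,z)$ and $\bar w=\E w_e$. Put $\gamma=2\eps/(p\bar w)$. Since $\bar w\ge z\,\P(r_e\ge z)\ge c\kappa^{-a}\eps z$, we can fix a small constant $\kappa$ so that $\gamma z\le1/2$. Then $\bar w\asymp m(\eps)$.

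Close each open edge independently with probability $\gamma w_e$. The result is a percolation with parameter $p(1-\gamma\bar w)=p_c-\eps$. An open path of $w$-length at most $k$ survives with probability at least $e^{-2\gamma k}$. Arguing as in \eqref{eq:short}, we see that almost surely for large $n$ every crossing has $w$-length at least $k:=c\,\bar w\,\eps^{-1/2}n$.

Define $f=\min(1,\operatorname{dist}/k)$ as in the proof of \eqref{eq:lengtharea}, now with the edge lengths $w_e\mathbf 1_{e\in H_n}$. Using $w_e\le r_e$ and the ergodic theorem again, we get
\[
\cC(n)\le\frac1{k^2}\sum_{e\in H_n}\frac{w_e^2}{r_e}\le\frac1{k^2}\sum_{e\in H_n}w_e\le\frac{C\eps^2\bar w\,n^d}{k^2}\le\frac{C\eps^3}{m(\eps)}\,n^{d-2}.\qedhere
\]
\end{proof}

\section{Open problems}

Our tree uses only a small fraction of the large critical clusters, so it says nothing about the constants.

\begin{conjecture}
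Under \eqref{eq:T}, the ratio $\sigma(p_c+\eps)/\eps^3$ converges as $\eps\downarrow0$.
\end{conjecture}

The condition $d>6$ enters our construction twice: in the factor $\ell^{6-d}$ of Lemma~\ref{lm:cluster} and in the exponent $R^{d-6}$ of Lemma~\ref{lm:block}. Theorem~\ref{thm:ACCFR} holds on every graph, but we do not know a tree that would prove even the following.

\begin{conjecture}
For $3\le d\le6$ there is $t<\infty$ such that $\sigma(p_c+\eps)\ge\eps^t$ for all small $\eps$.
\end{conjecture}

\end{document}
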